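\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\pr}[1]{\mathbb P\left\{#1\right\}}
\newcommand{\ux}{\mathbf x}
\newcommand{\uy}{\mathbf y}
\newcommand{\uz}{\mathbf z}
\newcommand{\uu}{\mathbf u}
\newcommand{\uw}{\mathbf w}
\newcommand{\uH}{\mathbf H}
\newcommand{\uG}{\mathbf G}
\newcommand{\uB}{\mathbf B}
\newcommand{\BL}{\boldsymbol\Lambda}
\newcommand{\BG}{\boldsymbol\Gamma}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\wt}{\widetilde}
\newcommand{\LOC}[1]{\textup{\textbf{(LOC.}}$#1$\textup{\textbf{)}}}
\DeclareMathOperator{\dist}{dist}
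\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Tr}{Tr}

\title{Multi-Particle Anderson Localisation\\ with Coulomb and Other Long-Range Interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chulaevsky and Suhov \cite{CS09} proved Anderson localisation at large disorder for $N$ particles on $\Z^d$ with a bounded interaction of finite range. We prove it, for all $N$ and $d$, whenever the mixed second differences of the pair potential decay like some power of the distance, however small, or even like $\exp(-a\ln^\theta r)$ with $\theta>0$. This includes the unscreened Coulomb potential in every dimension. The random potential is only required to have independent values with uniformly H\"older continuous distributions. We obtain pure point spectrum, exponential decay of all eigenfunctions, and strong dynamical localisation in the symmetrised distance.

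The method is a multi-scale analysis (MSA) in which distant groups of particles are kept as weakly coupled, finite-dimensional `baths'. A second ingredient is a two-volume Wegner-type bound in the symmetrised distance, valid for all H\"older continuous distributions.
\end{abstract}

\section{Introduction and the main result}\label{intro}

Localisation for an arbitrary fixed number of interacting lattice particles was established by Chulaevsky and Suhov \cite{CS09} and by Aizenman and Warzel \cite{AW09}, for interactions of finite range. The case of Coulomb interactions is listed among the remaining challenges in \cite[Section 4]{AW10}. Here we settle it in the regime of large disorder.

Points $x\in\Z^d$ are called positions, and points $\ux=(x_1,\dots,x_n)\in\Z^{nd}$, $1\le n\le N$, are called configurations. The sup-norm is denoted by $\|\cdot\|$. We write $\ux\sim\uy$ if $\uy$ is obtained from $\ux$ by moving one particle to one of the $2d$ nearest sites. The $n$-particle Hamiltonian in $\ell_2(\Z^{nd})$ is
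\begin{equation}\label{H}
\begin{gathered}
\uH^{(n)}\phi(\ux)=\sum_{\uy\sim\ux}\phi(\uy)+\big[U(\ux)+gW(\ux;\omega)\big]\phi(\ux),\\
W(\ux;\omega)=\sum_{i=1}^nV(x_i;\omega),\qquad U(\ux)=\sum_{1\le i<i'\le n}\Phi(x_i,x_{i'}).
\end{gathered}
\end{equation}
It is self-adjoint on the domain of the multiplication operator $U+gW$. The kinetic term is the usual sum of one-particle terms, as in \cite[Eqn (3.2)]{CS09}.

The real random variables $V(x)$, $x\in\Z^d$, are assumed independent. We suppose that, for some $A\in(0,1]$ and $C_V\ge1$,
\begin{equation}\label{V}
\pr{V(x)\in I}\le C_V|I|^A\quad\text{for all $x\in\Z^d$ and all bounded intervals $I$.}
\end{equation}
For IID variables this is the hypothesis of \cite{CS09}. Observe that \eqref{V}, with the same constants, survives the addition of any non-random function to $V$.

The pair potential $\Phi:\Z^d\times\Z^d\to\R$ is symmetric, and may be unbounded. We suppose that there are $a>0$, $\theta\in(0,1]$, $C_\Phi<\infty$ and $r_0\ge2$ such that
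\begin{equation}\label{Phi}
\big|\Phi(x+e,y+e')-\Phi(x+e,y)-\Phi(x,y+e')+\Phi(x,y)\big|\le C_\Phi\exp\big(-a\ln^\theta\|x-y\|\big)
\end{equation}
whenever $\|x-y\|\ge r_0$ and $e,e'$ are nearest neighbours of the origin. For $\theta=1$ the right-hand side is $C_\Phi\|x-y\|^{-a}$. We refer to $N,d,A,C_V,a,\theta,C_\Phi,r_0$ as \emph{the data}.

Decay is measured in the symmetrised distance
\[
\rho(\ux,\uy)=\min_{\sigma\in\mathfrak S_n}\ \max_{1\le i\le n}\|x_i-y_{\sigma(i)}\|.
\]
This is an integer-valued pseudo-metric, and $\big|\|\ux\|-\|\uy\|\big|\le\rho(\ux,\uy)$. Our main result is

\begin{Thm}\label{Main}
Let $N,d\ge1$ and assume \eqref{V} and \eqref{Phi}. For every $m>0$ there is $g^*<\infty$, depending only on $m$ and the data, such that the following holds for $|g|\ge g^*$.

{\rm(A)} With probability one, $\uH^{(N)}(\omega)$ has pure point spectrum, and for each $\epsilon\in(0,1)$ there is $C_\epsilon(\omega)<\infty$ such that every normalised eigenfunction $\Psi$ has a centre $\uu$ with
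\begin{equation}\label{A}
|\Psi(\ux)|\le C_\epsilon(\omega)\,e^{\|\uu\|^\epsilon}\,e^{-m\rho(\ux,\uu)},\qquad \ux\in\Z^{Nd}.
\end{equation}
In particular, $|\Psi(\ux)|\le C_\Psi\, e^{-m\|\ux\|}$.

{\rm(B)} Put $\vartheta=\theta^{2N}$. With constants $C_*,c_*>0$ depending only on the data,
\begin{equation}\label{B}
\mathbb E\Big[\sup_{|f|\le1}\big|\langle\delta_\ux,f(\uH^{(N)})\delta_\uy\rangle\big|\Big]
\le C_*\exp\Big(-\exp\big(c_*\ln^{\vartheta}(1+\rho(\ux,\uy))\big)\Big)
\end{equation}
for all $\ux,\uy\in\Z^{Nd}$. The supremum is over Borel functions on $\R$.
\end{Thm}

The bound \eqref{B} decays faster than any power of $\rho$. For $\theta=1$ it is at most $C_*\exp(-\rho^{c_*})$.

\medskip\noindent
\textbf{Remarks. 1.} Condition \eqref{Phi} holds for every interaction of finite range, so Theorem \ref{Main} contains \cite[Theorem 1.1]{CS09}. It also holds, with $\theta=1$, in each of these cases:
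\begin{itemize}
\item $|\Phi(x,y)|\le C(1+\|x-y\|)^{-a}$ for some $a>0$, with no smoothness assumed;
\item $\Phi(x,y)$ is, for $x\ne y$, a constant multiple of $|x-y|^\alpha$ with $\alpha<2$, or of $\ln|x-y|$, where $|\cdot|$ is the Euclidean norm.
\end{itemize}
Thus $1/r$ is covered in all dimensions, and so are the electrostatic potentials $-r$ ($d=1$), $-\ln r$ ($d=2$) and $r^{2-d}$ ($d\ge3$), with either sign.

\smallskip\noindent
\textbf{2.} The theorem passes to bosons and fermions by restriction. The threshold $g^*$ is unaffected by a non-random background potential, and by the strength of the on-site interaction.

\smallskip\noindent
\textbf{3.} The closest earlier results are the following. Interactions bounded by $Ce^{-cr^\zeta}$ were treated by Chulaevsky \cite{C11,C14}, Chulaevsky and Suhov \cite{CS17}, and Fauser and Warzel \cite{FW}. The only result on power laws known to us is also in \cite{FW}. It concerns the bottom of the spectrum of a continuum model with $|\Phi|\le Cr^{-p}$, and requires $N<(p+8d)/(48d)$; for two particles this means $p>88d$. Theorem \ref{Main} imposes no relation between the exponent, $N$ and $d$.

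The bounds of \cite{AW09,KN,FW} are in the Hausdorff distance, which does not detect the transfer of a particle between two occupied regions. Bounds in the distance $\rho$ were obtained in \cite{C11,CS17,BM} under stronger assumptions on $V$, which control the conditional distributions of sample means. To our knowledge, \eqref{B} under \eqref{V} alone is new even for interactions of finite range.

\smallskip\noindent
\textbf{4.} For rapidly decaying interactions and more regular $V$, the \emph{rates} of decay of correlators in \cite{AW09,KN} are better than that in \eqref{B}; we do not improve those rates. We also make no claim about the growth of $g^*$ with $N$.

\medskip
We now introduce finite volumes. For real $L\ge0$ put
\[
\Lambda_L(x)=\{z\in\Z^d:\|z-x\|\le L\},\qquad \uB_L(\ux)=\{\uz\in\Z^{nd}:\rho(\ux,\uz)\le L\}.
\]
For finite $\BL\subset\Z^{nd}$, let $\uH_{\BL}$ be the restriction of $\uH^{(n)}$ to $\ell_2(\BL)$, and let $\uG_{\BL}(\ux,\uy;E)$ be the kernel of $(\uH_{\BL}-E)^{-1}$. Connectedness in $\Z^d$ always refers to nearest-neighbour bonds.

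\begin{Def}\label{DefBox}
For $Q\subset\Z^d$ and $\uu\in Q^n$, let $\BL(Q,\uu)$ be the set of those $\ux\in Q^n$ which have as many particles as $\uu$ in each connected component of $Q$. If $L\ge3$ and $Q\subset\bigcup_i\Lambda_L(u_i)$, we call $\BL(Q,\uu)$ a \emph{box of size $L$}. For $\uy\in\BL=\BL(Q,\uu)$ and $r\ge3$, the \emph{sub-box} of size $r$ at $\uy$ is
\[
\BL_r(\uy)=\BL\Big(Q\cap\bigcup\nolimits_i\Lambda_r(y_i),\ \uy\Big)\subset\BL .
\]
\end{Def}

Boxes are invariant under permutations of the particles. Put $C_0=N(N+2d)$. A box $\BL$ of size $L$ satisfies
\begin{equation}\label{size}
|\BL|\le\big(N(2L+1)^d\big)^N\le L^{C_0},\qquad \rho(\ux,\uy)\le3NL-1\quad(\ux,\uy\in\BL).
\end{equation}
For the second bound, note that a component of $Q$ projects on each axis onto an interval of at most $n(2L+1)\le3NL$ integers. Moreover, for arbitrary $Q$,
\begin{equation}\label{exit}
\uz\in\BL_r(\uy),\quad\uz'\in\BL\setminus\BL_r(\uy),\quad\uz\sim\uz'
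\quad\Longrightarrow\quad r<\rho(\uy,\uz')\le3Nr,\quad\rho(\uy,\uz)\ge r/2 .
\end{equation}
Indeed, the particle that moves must land outside $\bigcup_i\Lambda_r(y_i)$, since otherwise it would stay in its component.

\begin{Def}\label{DefLoc}
Let $\BL$ be a box of size $L$. For an eigenvalue $\lambda$ of $\uH_{\BL}$ with eigenprojection $P_\lambda$, set $p_\lambda(\ux)=\|\one_\ux P_\lambda\|$. This is the largest size at $\ux$ of a normalised eigenvector with eigenvalue $\lambda$. The box is \emph{$\mu$-localised} if
\[
p_\lambda(\ux)\,p_\lambda(\uy)\le e^{-\mu\rho(\ux,\uy)}\quad\text{for all $\lambda$ and all $\ux,\uy\in\BL$ with $\rho(\ux,\uy)\ge L/2$.}
\]
\end{Def}

The next statement, proved in Section \ref{AppB}, reduces our task to finite volumes.

\begin{Thm}\label{Red}
Let $|g|\ge1$, $M\ge2$, $c_1\in(0,1/4]$, $\vartheta\in(0,1]$, and $\gamma(L)=\exp(c_1\ln^\vartheta L)$. Suppose that, for all $L\ge3$, each $N$-particle box of size $L$ is $M$-localised with probability at least $1-e^{-\gamma(L)}$. Then {\rm(A)} holds with $m=M/(39N^2)$, and \eqref{B} holds with $c_*=c_1/2$ and with $C_*$ depending only on $M,c_1,\vartheta$ and the data.
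\end{Thm}

Let us describe the strategy. As in \cite{CS09,AW09}, we distinguish configurations forming a single cluster from those which split into two distant groups. In those papers a split box is compared with a tensor product of smaller systems. For a slowly decaying interaction, the error in this comparison is far larger than the exponentially small quantities to be estimated.

We therefore keep the coupling. One group is treated as an internal degree of freedom of the other, a \emph{bath}, and decay is proved only in the coordinates of the other group. Then the roles are exchanged. In a small enough sub-box, the coupling is bounded by a large negative power of the dimension of the bath. So the bath can be removed at scales comparable to the logarithm of its dimension, while at larger scales it costs only an affordable factor in the Wegner bound. The remaining group may split again, which leads to nested baths.

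The variable-energy MSA goes back to \cite{FS,FMSS,DK}. Running it on eigenfunctions follows \cite{C11,EK,BM}. We have not found the induction over baths, or the determinant argument of Section \ref{AppA}, in earlier work on this problem.

\section{The $N$-particle MSA scheme with baths}\label{Scheme}

Fix $M\ge2$ and define, in this order, for $1\le j\le2N$,
\begin{equation}\label{const}
K=\frac{3000NC_0}{A},\quad M_j=4^{2N-j}M,\quad\bar m=2M_1,\quad\beta=K(3N\bar m+2),\quad
c=\min\Big\{\frac1K,\frac{a}{4(\beta+2)}\Big\}.
\end{equation}
For $L\ge3$ put
\begin{equation}\label{funcs}
h(L)=\exp(c\ln^\theta L),\qquad m_j(L)=M_j\Big(1+\frac1{\ln L}\Big),\qquad
\gamma_j(L)=\exp\big((c/2)^j(\ln L)^{\theta^j}\big).
\end{equation}
Then $M_j\le m_j(L)\le2M_j\le\bar m$, the function $\gamma_j(L)$ decreases in $j$, and $h(L)\le L^{1/10}$. The phrase `for large $L$' will refer to a threshold depending only on $M$ and the data. In particular, it does not depend on $g$, as long as $|g|\ge1$.

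\begin{Def}\label{DefBath}
A \emph{bath} $\cB$ of depth $k\ge0$ over a box $\BL$ consists of the following non-random objects, for $i=1,\dots,k$:
\begin{itemize}
\item a finite-dimensional Hilbert space $\cH_i$ and a Hermitian operator $D_i$ in $\cH_i$;
\item Hermitian operators $Y_i(\ux)$ in $\cH_1\otimes\dots\otimes\cH_i$, $\ux\in\BL$, invariant under permutations of $\ux$.
\end{itemize}
These operators are extended by the identity to $\cH=\cH_1\otimes\dots\otimes\cH_k$. For $\BG\subset\BL$ we set
\[
\uH^{\cB}_{\BG}=\uH_{\BG}\otimes\one+\sum_{i=1}^k\big(D_i+Y_i(\ux)\big)\qquad\text{in }\ell_2(\BG;\cH).
\]
The bath is \emph{$L$-admissible} if there are numbers $t_1,\dots,t_k$ such that
\begin{equation}\label{adm}
\ln L\le t_1,\qquad Kt_i\le t_{i+1},\qquad K^2t_k\le L,\qquad
\dim\cH_i\le e^{C_0t_i},\qquad\|Y_i(\ux)\|\le e^{-\beta t_i}.
\end{equation}
For $k=0$ we have $\cH=\mathbb C$, and there is no condition.
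\end{Def}

No bound is imposed on $D_i$. When the bath is fixed we omit the superscript $\cB$. Eigenvectors are now $\cH$-valued, Green's functions are operator-valued, and Definition \ref{DefLoc} applies unchanged. The function $p_\lambda$ is invariant under permutations. The events used below are semi-algebraic conditions on finitely many variables $V(x)$, hence are Borel.

We always have $n\ge1$ and $n+k\le N$. For a box of size $L$ with an $L$-admissible bath, put $t=t_k$ if $k\ge1$ and $t=\ln L$ if $k=0$. By \eqref{size} and \eqref{adm},
\begin{equation}\label{X}
\ln L\le t\le L,\qquad X:=|\BL|\dim\cH\le e^{NC_0t}.
\end{equation}

The property to be established involves the index $j=2n+k\in\{2,\dots,2N\}$.

\medskip\noindent
\LOC{n,k,L}\quad\emph{For every family of independent variables $V(x)$ obeying \eqref{V}, every $n$-particle box $\BL$ of size $L$, and every $L$-admissible bath of depth $k$ over it,}
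\[
\pr{\BL\text{ is not $m_j(L)$-localised}}\le e^{-\gamma_j(L)}.
\]

Resonances are controlled by the following bound, which needs no induction. It is proved in Section \ref{AppA}.

\begin{Lem}\label{Weg}
Let $|g|\ge1$, $r\ge1$, and let $\ux,\uy\in\Z^{nd}$ satisfy $\rho(\ux,\uy)>4nr$. Let $\BG\subset\uB_r(\ux)$ and $\BG'\subset\uB_r(\uy)$ be non-empty sets, equipped with any baths such that $\uH_{\BG}$ and $\uH_{\BG'}$ act in spaces of dimension at most $X$. Then, for all $\epsilon>0$,
\[
\pr{\dist(\spec\uH_{\BG},\spec\uH_{\BG'})\le\epsilon}\le4C_V\big(2n(2r+1)^d\big)^2X^4\epsilon^A .
\]
\end{Lem}

The initial step of the MSA is

\begin{Thm}\label{Init}
For every $L_1\ge3$ there is $g_0\ge1$, depending only on $L_1$, $M$ and the data, such that \LOC{n,k,L} holds for $|g|\ge g_0$, all $n,k$ and all $L\in[3,L_1]$.
\end{Thm}

\begin{proof}
Put $D=\sum_iD_i$ and $F(\ux)=U(\ux)+gW(\ux)+D$. Then $\uH_{\BL}$ differs from multiplication by $F$ by an operator of norm at most $2Nd+N\le3Nd$. Let $T=3Nd\exp(3N\bar mL_1)$.

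If $\rho(\ux,\uy)>0$, some site $z$ carries different numbers of particles in $\ux$ and in $\uy$. Each difference between an eigenvalue of $F(\ux)$ and one of $F(\uy)$ is then an affine function of $V(z)$, with slope at least $|g|$ in modulus. So, outside an event of probability at most $X^2C_V(4T/|g|)^A$,
\[
\dist(\spec F(\ux),\spec F(\uy))>2T\quad\text{for all $\ux,\uy\in\BL$ with $\rho(\ux,\uy)>0$.}
\]
By \eqref{X}, this probability is at most $e^{-\gamma_1(L_1)}$ when $|g|$ is large.

Given an eigenvalue $\lambda$ and such a pair, one of the two configurations, say $\ux$, has $\dist(\lambda,\spec F(\ux))>T$. The eigenvalue equation at $\ux$ gives $p_\lambda(\ux)\le3Nd/T$. By \eqref{size}, this is at most $e^{-\bar m\rho(\ux,\uy)}$. Since $p_\lambda(\uy)\le1$, the box is $\bar m$-localised.
\end{proof}

The inductive step is

\begin{Thm}\label{Step}
There is $L_1$, depending only on $M$ and the data, with the following property. Let $|g|\ge1$ and $L>L_1$. If \LOC{n',k',L'} holds for all $n',k'$ and all $L'\in[3,L/2]$, then \LOC{n,k,L} holds for all $n,k$.
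\end{Thm}

Theorems \ref{Init} and \ref{Step} give \LOC{N,0,L} for all $L\ge3$, once $|g|\ge g_0$. Hence Theorem \ref{Red} applies with $c_1=(c/2)^{2N}$ and $\vartheta=\theta^{2N}$. Taking $M=\max\{2,39N^2m\}$ yields (A), and taking $M=2$ yields (B). Theorem \ref{Main} follows, with $g^*$ the larger of the two thresholds.

To prove Theorem \ref{Step}, we fix a box $\BL$ of size $L$ with an $L$-admissible bath, and consider two cases.

\smallskip
(I) $k\ge1$ and $K^2t_k>h(L)$.

\smallskip
(II) $k=0$, or $k\ge1$ and $K^2t_k\le h(L)$.

\smallskip\noindent
Section \ref{Tools} contains the arguments common to both. Case (I) is treated in Section \ref{CaseI}, and case (II) in Sections \ref{PI} and \ref{FI}. In both cases the probabilities will be added up by means of

\begin{Lem}\label{Num}
For large $L$, all $\ell\ge h(L)/K$ and $2\le j\le2N$,
\[
2L^{C_0}e^{-\gamma_{j-1}(\ell)}+e^{-L^{1/10}}+e^{-A\ell/2}\le e^{-\gamma_j(L)}.
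\]
\end{Lem}

\begin{proof}
For large $L$ we have $\ln\ell\ge\frac34c\ln^\theta L$. As $\frac34c<1$ and $\theta^{j-1}\le1$, it follows that
\[
\ln\gamma_{j-1}(\ell)\ge(c/2)^{j-1}\cdot\tfrac34c\,(\ln L)^{\theta^j}=\tfrac32\ln\gamma_j(L).
\]
Also, $\gamma_j(L)/\ln L\to\infty$ and $\gamma_j(L)\le h(L)^{1/2}\le L^{1/20}$. So each of the three terms is $o(e^{-\gamma_j(L)})$, uniformly in $\ell$.
\end{proof}

\section{From regular configurations to localised boxes}\label{Tools}

In this section $L$ is large. We are given non-random numbers $\ell,b$, an integer $J\ge1$, and radii $r(\uy)$, $\uy\in\BL$, such that
\begin{equation}\label{par}
\ell\ge\max\{Kt,\,h(L)/K\},\qquad\ell\le r(\uy)\le\frac b{3N},\qquad R:=10Jb\le L .
\end{equation}
Write $\BG(\uy)=\BL_{r(\uy)}(\uy)$. By \eqref{X} and \eqref{par}, $X^2\le e^{\ell/2}$, so for large $L$
\begin{equation}\label{pref}
12Nd\,e^{\bar m}X^2\le e^\ell .
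\end{equation}
We shall use the following standard identity. If $\uH_{\BL}\psi=E\psi$, $\uy\in\BG\subset\BL$ and $E\notin\spec\uH_{\BG}$, then
\begin{equation}\label{GRI}
\psi(\uy)=-\sum_{\uz\in\BG,\ \uz'\in\BL\setminus\BG,\ \uz\sim\uz'}\uG_{\BG}(\uy,\uz;E)\,\psi(\uz').
\end{equation}
The sum has at most $2NdX$ terms.

\begin{Def}
The \emph{test sets} of $\uy\in\BL$ are $\BG(\uy)$ and the sets $\BL\cap\uB_q(\uy)$ with integer $q\in[0,R]$. We call $\uy$ \emph{$E$-resonant} ($E$-R) if $\dist(E,\spec\uH_{\BG})<e^{-\ell}$ for one of its test sets $\BG$. Let $\cS$ be the event that, for every $E\in\R$, any two $E$-R configurations are at distance $\rho\le4NR$.
\end{Def}

\begin{Lem}\label{Sep}
We have $\mathbb P(\cS^{\rm c})\le e^{-A\ell/2}$.
\end{Lem}

\begin{proof}
The test sets of $\uy$ lie in $\uB_R(\uy)$, and there are at most $L+2\le L^2$ of them. Apply Lemma \ref{Weg}, with $r=R$ and $\epsilon=2e^{-\ell}$, to the test sets of all pairs at distance greater than $4NR$. Since $2n(2R+1)^d\le2L^{C_0}$,
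\[
\mathbb P(\cS^{\rm c})\le X^2L^4\cdot32C_VL^{2C_0}X^4e^{-A\ell}\le32C_V\,e^{12NC_0t-A\ell}.
\]
Here $12NC_0t\le A\ell/4$ by the choice of $K$, and $\ell$ is large.
\end{proof}

\begin{Def}
A configuration $\uy\in\BL$ is \emph{$\mu$-regular} if, whenever $\uH_{\BL}\psi=E\psi$ and $\uy$ is not $E$-R,
\begin{equation}\label{reg}
\|\psi(\uy)\|\le\frac12\ \max_{\uz\in\BL\cap\uB_b(\uy)}e^{-\mu\rho(\uy,\uz)}\|\psi(\uz)\| .
\end{equation}
\end{Def}

\begin{Lem}\label{RegLem}
Let $0<\nu\le\bar m$, $r=r(\uy)$ and $\BG=\BG(\uy)$. Suppose that
\begin{equation}\label{GF}
\|\uG_{\BG}(\uy,\uz;E)\|\le3Xe^{\ell}e^{-\nu\rho(\uy,\uz)}
\end{equation}
whenever $\uz\in\BG$, $\rho(\uy,\uz)\ge r/2$ and $\dist(E,\spec\uH_{\BG})\ge e^{-\ell}$. Then $\uy$ is $(\nu-2\ell/r)$-regular. The hypothesis holds if $\BG$ is $\nu$-localised.
\end{Lem}

\begin{proof}
Insert \eqref{GF} in \eqref{GRI}, and use \eqref{exit}, \eqref{pref} and $\rho(\uy,\uz)\ge\rho(\uy,\uz')-1$. This gives
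\[
\|\psi(\uy)\|\le\tfrac12e^{2\ell}\max_{r<\rho(\uy,\uz')\le b}e^{-\nu\rho(\uy,\uz')}\|\psi(\uz')\|.
\]
In this range $e^{2\ell}\le e^{(2\ell/r)\rho(\uy,\uz')}$, which proves regularity. The last assertion follows from
\begin{equation}\label{expand}
\|\uG_{\BG}(\uy,\uz;E)\|\le\sum_{\lambda\in\spec\uH_{\BG}}\frac{p_\lambda(\uy)p_\lambda(\uz)}{|\lambda-E|},
\end{equation}
where $p_\lambda$ refers to $\uH_{\BG}$ and the sum has at most $X$ terms.
\end{proof}

The next lemma is deterministic. Its proof is a maximum principle with an Agmon-type weight which is constant near the irregular configurations.

\begin{Lem}\label{Det}
Let $\mu\ge1$. Suppose that $\cS$ occurs, and that the configurations in $\BL$ which are not $\mu$-regular are covered by fewer than $J$ balls $\uB_b(\uy^{(i)})$. Then, for all eigenvalues $\lambda$ of $\uH_{\BL}$ and all $\ux,\ux'\in\BL$,
\[
p_\lambda(\ux)p_\lambda(\ux')\le\exp\big(-\mu\,[\rho(\ux,\ux')-160NJ^2b]\big).
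\]
\end{Lem}

\begin{proof}
Fix $\lambda$. Let $\uw$ be a $\lambda$-R configuration if there is one, and any point of $\BL$ otherwise. All $\lambda$-R configurations lie in $\uB_{4NR}(\uw)$. Put
\[
I=[0,5NR]\cup\bigcup_i\big[\rho(\uy^{(i)},\uw)-R,\ \rho(\uy^{(i)},\uw)+R\big],\qquad
F(\ux)=\mu\,\big|[0,\rho(\ux,\uw)]\setminus I\big|,
\]
where $|\cdot|$ is Lebesgue measure. The function $F$ is $\mu$-Lipschitz for $\rho$, vanishes on $\uB_{5NR}(\uw)$, and is constant on each $\uB_R(\uy^{(i)})$. Moreover, $|I|\le8NJR=80NJ^2b$.

Let $\psi$ be a normalised eigenvector with eigenvalue $\lambda$, and let $\uy$ maximise $e^{F}\|\psi\|$ over $\BL$. We claim that $\rho(\uy,\uw)\le5NR$. Suppose not. Then no configuration in $\uB_R(\uy)$ is $\lambda$-R.

If $\uy$ is $\mu$-regular, then \eqref{reg} and the Lipschitz property show that the maximum is at most half of itself. This is impossible, so $\uy\in\uB_b(\uy^{(i)})$ for some $i$.

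Choose an integer $q\in[1,6Jb]$ with $|q-\rho(\uy,\uy^{(i')})|>2b$ for all $i'$. This can be done, because at most $J(4b+1)\le5Jb$ integers are excluded. Every $\uz\in\BL$ with $|\rho(\uy,\uz)-q|\le b$ is then $\mu$-regular. Apply \eqref{GRI} to the test set $\BL\cap\uB_{q-1}(\uy)$, whose resolvent has norm at most $e^\ell$. By \eqref{pref}, we find $\uz_0\in\BL$ with
\[
\rho(\uy,\uz_0)=q,\qquad0<\|\psi(\uy)\|\le e^{2\ell}\|\psi(\uz_0)\|.
\]
As long as $\rho(\uz_0,\uz_l)\le b$, the configuration $\uz_l$ is $\mu$-regular and not $\lambda$-R. So \eqref{reg} provides $\uz_{l+1}\in\BL\cap\uB_b(\uz_l)$ with
\[
\|\psi(\uz_l)\|\le\tfrac12e^{-\mu\rho(\uz_l,\uz_{l+1})}\|\psi(\uz_{l+1})\|.
\]
The norm at least doubles at each step, so the process stops, at a configuration $\uz_*$ with $b<\rho(\uz_0,\uz_*)\le2b$. By the triangle inequality and $b\ge3\ell$,
\[
\|\psi(\uy)\|\le e^{2\ell-\mu b}\|\psi(\uz_*)\|<\|\psi(\uz_*)\|.
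\]
But $\rho(\uy^{(i)},\uz_*)\le b+6Jb+2b\le R$, so $F(\uz_*)=F(\uy)$. This contradicts the choice of $\uy$ and proves the claim.

Thus $F(\uy)=0$, and $\|\psi(\ux)\|\le e^{-F(\ux)}$ for all $\ux$. Since $F$ does not depend on $\psi$,
\[
p_\lambda(\ux)\le\exp\big(-\mu[\rho(\ux,\uw)-80NJ^2b]\big).
\]
It remains to multiply the bounds for $\ux$ and $\ux'$.
\end{proof}

\section{Case I: Removal of the outermost bath}\label{CaseI}

Here $k\ge1$ and $K^2t_k>h(L)$. Choose
\[
\ell=Kt_k,\qquad r(\uy)=\ell,\qquad b=3N\ell,\qquad J=1 .
\]
Then $h(L)/K<\ell\le L/K$, and \eqref{par} holds. Let $\cB^-$ be the bath of depth $k-1$ obtained by deleting $\cH_k,D_k,Y_k$. It is $\ell$-admissible: if $k\ge2$, then $\ln\ell\le\ln L\le t_1$ and $K^2t_{k-1}\le Kt_k=\ell$.

\begin{Lem}\label{Peel}
If $\BG=\BG(\uy)$ is $4M_j$-localised with the bath $\cB^-$, then $\uy$ is $3M_j$-regular with the bath $\cB$.
\end{Lem}

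\begin{proof}
Put $\nu=4M_j\le\bar m$ and $\uH^0=\uH^{\cB^-}_{\BG}\otimes\one+\one\otimes D_k$. By \eqref{adm} and \eqref{const},
\[
\|\uH^{\cB}_{\BG}-\uH^0\|\le e^{-\beta t_k}=e^{-(3N\bar m+2)\ell}\le\tfrac12e^{-\ell}.
\]
Let $\dist(E,\spec\uH^{\cB}_{\BG})\ge e^{-\ell}$. Then $\dist(E,\spec\uH^0)\ge\frac12e^{-\ell}$, and the two resolvents differ in norm by at most $2e^{-3N\bar m\ell}$. By \eqref{size}, this is at most $2e^{-\nu\rho(\uy,\uz)}$ for every $\uz\in\BG$.

In an eigenbasis of $D_k$, the resolvent of $\uH^0$ is block diagonal. Its blocks are the resolvents of $\uH^{\cB^-}_{\BG}$ at the energies $E-\alpha$, $\alpha\in\spec D_k$. By \eqref{expand}, its kernel at $(\uy,\uz)$ has norm at most $2Xe^\ell e^{-\nu\rho(\uy,\uz)}$ when $\rho(\uy,\uz)\ge\ell/2$. Hence \eqref{GF} holds. Lemma \ref{RegLem} applies, and $\nu-2\ge3M_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Step} in case \rm(I)]
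The pair $(n,k-1)$ has index $j-1$, and $m_{j-1}(\ell)\ge4M_j$. Use \LOC{n,k-1,\ell} together with Lemmas \ref{Peel} and \ref{Sep}. Outside an event of probability at most
\[
L^{C_0}e^{-\gamma_{j-1}(\ell)}+e^{-A\ell/2}\le e^{-\gamma_j(L)}
\]
(see Lemma \ref{Num}), the event $\cS$ occurs and all $\uy\in\BL$ are $3M_j$-regular. Now $160NJ^2b=480N^2\ell\le L/6$, since $K\ge3000N^2$. For $\rho(\ux,\ux')\ge L/2$, Lemma \ref{Det} therefore gives
\[
p_\lambda(\ux)p_\lambda(\ux')\le e^{-2M_j\rho(\ux,\ux')}\le e^{-m_j(L)\rho(\ux,\ux')}.\qedhere
\]
\end{proof}

\section{Case II: Partially interactive configurations}\label{PI}

In case (II) we choose
\begin{equation}\label{parII}
\ell=h(L),\qquad s=L^{1/2},\qquad b=18Ns,\qquad J=\lceil L^{1/10}\rceil .
\end{equation}
We borrow the following terms from \cite{CS09}, although the two groups below do still interact.

\begin{Def}
A configuration $\uy\in\BL$ is \emph{partially interactive} (PI) if its particles can be divided into two non-empty groups at distance greater than $4s$ from each other. Otherwise it is \emph{fully interactive} (FI). We put $r(\uy)=\ell$ if $\uy$ is PI, and $r(\uy)=s$ if $\uy$ is FI.
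\end{Def}

Conditions \eqref{par} hold for large $L$; for $k=0$ this uses $h(L)/\ln L\to\infty$.

Fix a PI configuration $\uy$ in $\BL=\BL(Q,\uu)$. After a permutation, $\uy=(\uy',\uy'')$, where the two groups have $n'$ and $n''=n-n'$ particles. Put
\[
Q'=Q\cap\bigcup_i\Lambda_\ell(y'_i),\quad Q''=Q\cap\bigcup_i\Lambda_\ell(y''_i),\quad
\BG'=\BL(Q',\uy'),\quad\BG''=\BL(Q'',\uy'').
\]
The sets $Q'$ and $Q''$ are at distance greater than $4s-2\ell>1$. So $\BG(\uy)$ is a disjoint union of permuted copies of $\BG'\times\BG''$, one for each choice of the $n'$ particles lying in $Q'$. There is no hopping between different copies.

The interaction between the groups is $U_\times(\uz',\uz'')=\sum_{i,i'}\Phi(z'_i,z''_{i'})$. Define its non-separable part $\wt U$ by
\begin{equation}\label{split}
U_\times(\uz',\uz'')=U_\times(\uz',\uy'')+U_\times(\uy',\uz'')-U_\times(\uy',\uy'')+\wt U(\uz',\uz'').
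\end{equation}
The next lemma is the only place where \eqref{Phi} is used.

\begin{Lem}\label{Coup}
For large $L$, we have $|\wt U|\le\ell^{-\beta}$ on $\BG'\times\BG''$.
\end{Lem}

\begin{proof}
The function $\wt U$ is invariant under permutations within each group. By \eqref{size}, we may assume that $\|\uz'-\uy'\|\le3N\ell$ and $\|\uz''-\uy''\|\le3N\ell$. Join $y'_i$ to $z'_i$, and $y''_{i'}$ to $z''_{i'}$, by shortest lattice paths. Each path has at most $3Nd\ell$ steps, and the two paths are at distance at least $4s-6N\ell\ge s\ge r_0$.

Telescoping along both paths writes the $(i,i')$ term of $\wt U$ as a sum of at most $(3Nd\ell)^2$ mixed differences as in \eqref{Phi}. Since $\ln^\theta s\ge\frac12\ln^\theta L=\frac1{2c}\ln\ell$,
\[
|\wt U|\le9N^4d^2C_\Phi\,\ell^{\,2-a/(2c)}\le9N^4d^2C_\Phi\,\ell^{-2\beta-2}\le\ell^{-\beta}.\qedhere
\]
\end{proof}

\begin{Lem}\label{PILem}
Under the hypothesis of Theorem \ref{Step}, for large $L$ and each PI configuration $\uy$,
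\[
\pr{\BG(\uy)\text{ is not $4M_j$-localised}}\le2e^{-\gamma_{j-1}(\ell)}.
\]
\end{Lem}

\begin{proof}
Condition on the values of $V$ in $Q''$. This does not change the distribution of $V$ in $Q'$. We shall identify $\uH^{\cB}_{\BG'\times\BG''}$ with an $n'$-particle operator in $\BG'$ having a bath $\wt\cB$ of depth $k+1$.

The first term on the right of \eqref{split} is a non-random one-body potential for $\uz'$. We absorb it by replacing $V(x)$ with
\[
\wt V(x)=V(x)+g^{-1}\sum_{i'}\Phi(x,y''_{i'}),
\]
which again obeys \eqref{V}. The second group becomes the innermost part of the bath:
\[
\wt\cH_1=\ell_2(\BG''),\quad
\wt D_1=\uH_{\BG''}+U_\times(\uy',\cdot)-U_\times(\uy',\uy''),\quad
\wt Y_1(\uz')=\wt U(\uz',\cdot),\quad\wt t_1=\ln\ell .
\]
Here $\uH_{\BG''}$ is the $n''$-particle operator without a bath; it is non-random after the conditioning. For $1\le i\le k$ put
\[
\wt\cH_{i+1}=\cH_i,\qquad\wt D_{i+1}=D_i,\qquad
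\wt Y_{i+1}(\uz')=\bigoplus_{\uz''\in\BG''}Y_i(\uz',\uz''),\qquad\wt t_{i+1}=t_i .
\]
Then $\uH^{\cB}_{\BG'\times\BG''}$ equals $\uH^{\wt\cB}_{\BG'}$, the latter taken with the potential $\wt V$.

Let us check that $\wt\cB$ is $\ell$-admissible. The first condition in \eqref{adm} is an equality. The bounds on $\dim\wt\cH_1$ and $\wt Y_1$ are \eqref{size} and Lemma \ref{Coup}, and those for higher indices are inherited from $\cB$. If $k\ge1$, then
\[
K\wt t_1=Kc\ln^\theta L\le\ln L\le t_1=\wt t_2,\qquad K^2\wt t_{k+1}=K^2t_k\le\ell,
\]
the last inequality being the definition of case (II). If $k=0$, then $K^2\wt t_1=K^2\ln\ell\le\ell$ for large $L$.

The pair $(n',k+1)$ satisfies $n'+k+1\le N$, and its index is $2n'+k+1\le j-1$. Apply \LOC{n',k+1,\ell} and integrate over the values of $V$ in $Q''$. Then repeat the argument with the groups exchanged. With probability at least $1-2e^{-\gamma_{j-1}(\ell)}$, both $\BG'$ and $\BG''$ are $4M_j$-localised with their respective baths. Assume that this is so.

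Let $P_\lambda$ be an eigenprojection of $\uH^{\cB}_{\BG'\times\BG''}$. For $\uz=(\uz',\uz'')$ we have
\[
\|\one_\uz P_\lambda\|\le\min\big\{\|\one_{\{\uz'\}\times\BG''}P_\lambda\|,\ \|\one_{\BG'\times\{\uz''\}}P_\lambda\|\big\}.
\]
The two norms on the right are the functions $p_\lambda$ for $\BG'$ and $\BG''$ with their baths. Let $\uz,\uw\in\BG'\times\BG''$ satisfy $\rho(\uz,\uw)\ge\ell/2$. One of $\rho(\uz',\uw')$ and $\rho(\uz'',\uw'')$ is at least $\rho(\uz,\uw)$. Localisation of the corresponding group gives
\[
\|\one_\uz P_\lambda\|\,\|\one_\uw P_\lambda\|\le e^{-4M_j\rho(\uz,\uw)}.
\]
Finally, $\uH^{\cB}_{\BG(\uy)}$ is a direct sum of permuted copies of $\uH^{\cB}_{\BG'\times\BG''}$. Its function $p_\lambda$ is thus the permutation-invariant extension of $\uz\mapsto\|\one_\uz P_\lambda\|$. As $\rho$ is invariant under permutations of either argument, $\BG(\uy)$ is $4M_j$-localised.
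\end{proof}

\section{Case II: Fully interactive configurations}\label{FI}

We keep the parameters \eqref{parII}. If $\uy$ is FI, all its particles lie within distance $4Ns$ of $y_1$. Hence $\uH_{\BG(\uy)}$ depends only on the values of $V$ in $\Lambda_{5Ns}(y_1)$. Call an FI configuration $\uy$ \emph{singular} if $\BG(\uy)$ is not $m_j(s)$-localised.

\begin{Lem}\label{FILem}
Under the hypothesis of Theorem \ref{Step}, for large $L$, with probability at least $1-e^{-J}$ the singular configurations are covered by fewer than $J$ balls $\uB_b(\uy^{(i)})$.
\end{Lem}

\begin{proof}
The bath $\cB$ is $s$-admissible: if $k\ge1$, then $\ln s\le t_1$ and $K^2t_k\le h(L)\le s$. By \LOC{n,k,s}, a given FI configuration is singular with probability at most $e^{-\gamma_j(s)}$. These events are independent for FI configurations whose first particles are at mutual distances greater than $10Ns$. So the probability of finding $J$ singular configurations spaced in this way is at most
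\[
\big(L^{C_0}e^{-\gamma_j(s)}\big)^J\le e^{-J}.
\]
If there are no such $J$ configurations, take a maximal family $\{\uy^{(i)}\}$ of singular configurations with this spacing. Any singular $\uy$ has $\|y_1-y_1^{(i)}\|\le10Ns$ for some $i$. Therefore $\rho(\uy,\uy^{(i)})\le4Ns+10Ns+4Ns=b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Step} in case \rm(II)]
By Lemmas \ref{PILem}, \ref{FILem}, \ref{Sep} and \ref{Num}, outside an event of probability at most
\[
2L^{C_0}e^{-\gamma_{j-1}(\ell)}+e^{-J}+e^{-A\ell/2}\le e^{-\gamma_j(L)},
\]
the following hold:
\begin{itemize}
\item $\BG(\uy)$ is $4M_j$-localised for every PI configuration $\uy\in\BL$;
\item the singular FI configurations are covered by fewer than $J$ balls of radius $b$;
\item the event $\cS$ occurs.
\end{itemize}
Put $\mu=M_j\big(1+\frac{3}{2\ln L}\big)$. By Lemma \ref{RegLem}, all PI configurations are $\mu$-regular, since $4M_j-2\ge3M_j\ge\mu$. So are all non-singular FI configurations, since for large $L$
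\[
m_j(s)-\frac{2\ell}s\ge M_j\Big(1+\frac2{\ln L}\Big)-2L^{-2/5}\ge\mu .
\]
Thus Lemma \ref{Det} applies. We have $160NJ^2b\le CL^{7/10}$ with $C=C(N)$. For $\rho(\ux,\ux')\ge L/2$ we obtain
\[
p_\lambda(\ux)p_\lambda(\ux')\le\exp\big(-\mu(1-2CL^{-3/10})\rho(\ux,\ux')\big).
\]
For large $L$, $\mu(1-2CL^{-3/10})\ge M_j(1+1/\ln L)=m_j(L)$. Hence $\BL$ is $m_j(L)$-localised.
\end{proof}

All the sub-boxes used in the two cases have sizes in $[3,L/2]$, and only finitely many largeness conditions were imposed on $L$. This proves Theorem \ref{Step}.

\section{Appendix A. The two-volume bound}\label{AppA}

\begin{proof}[Proof of Lemma \ref{Weg}]
Step (1) is the known `weak separability' argument of Chulaevsky; see \cite[Section 2]{BM}. Steps (2) and (3) take the place of the conditioning on sample means used there. They rest on a bound for the logarithmic derivative of a polynomial, in the spirit of Cartan's lemma.

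\smallskip\noindent
\textbf{(1)} Link two of the $2n$ labelled points $x_1,\dots,x_n,y_1,\dots,y_n$ if they are at distance at most $2r$. The resulting clusters have diameter at most $4nr$. If every cluster contained as many $x$'s as $y$'s, we would have $\rho(\ux,\uy)\le4nr$. So some cluster contains $n_1$ of the $x$'s and $n_2\ne n_1$ of the $y$'s.

Let $S$ be the union of the cubes $\Lambda_r(\cdot)$ around the points of this cluster. Then $|S|\le2n(2r+1)^d$, and $S$ does not meet the cubes around the other points. Each configuration in $\BG$ has exactly $n_1$ particles in $S$, and each configuration in $\BG'$ has exactly $n_2$.

\smallskip\noindent
\textbf{(2)} The Hermitian matrix $\mathbf T=\uH_{\BG}\otimes\one-\one\otimes\uH_{\BG'}$ has dimension at most $X^2$. Its eigenvalues $\tau_l$ are the differences between the eigenvalues of the two operators. It is an affine function of the variables $V(z)$. Writing $\partial_z=\partial/\partial V(z)$, step (1) gives
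\[
\sum_{z\in S}\partial_z\mathbf T=g(n_1-n_2)\one .
\]
The polynomial $P(V)=\det(\mathbf T-i\epsilon)$ has no zeros for real $V$, and
\[
\sum_{z\in S}\frac{\partial_zP}{P}=g(n_1-n_2)\Tr(\mathbf T-i\epsilon)^{-1},\qquad
\operatorname{Im}\Tr(\mathbf T-i\epsilon)^{-1}=\sum_l\frac{\epsilon}{\tau_l^2+\epsilon^2}.
\]
If some $|\tau_l|\le\epsilon$, the last sum is at least $1/(2\epsilon)$. In that case there is $z\in S$ with
\begin{equation}\label{logder}
\big|\partial_zP/P\big|\ge(2\epsilon|S|)^{-1}.
\end{equation}

\smallskip\noindent
\textbf{(3)} Fix $z\in S$ and all the variables except $V(z)$. Then $P$ is a non-zero polynomial in $V(z)$ with at most $X^2$ complex roots $\zeta_l$, counted with multiplicity, and $\partial_zP/P=\sum_l(V(z)-\zeta_l)^{-1}$. So \eqref{logder} forces $V(z)$ to lie within $2\epsilon|S|X^2$ of a root. This confines $V(z)$ to at most $X^2$ intervals of length $4\epsilon|S|X^2$, determined by the other variables. Using independence and \eqref{V}, and summing over $z$, we bound the probability in question by
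\[
|S|\,X^2\,C_V\big(4\epsilon|S|X^2\big)^A\le4C_V|S|^2X^4\epsilon^A.\qedhere
\]
\end{proof}

\section{Appendix B. Passage to infinite volume}\label{AppB}

\begin{proof}[Proof of Theorem \ref{Red}]
Write $\uH=\uH^{(N)}$. For $\ux\in\Z^{Nd}$ consider the box $\BG_\ux=\BL\big(\bigcup_i\Lambda_L(x_i),\ux\big)$ of size $L$. It is a sub-box of $\Z^{Nd}=\BL(\Z^d,\ux)$, so \eqref{exit} applies to it. Put
\[
I_\ux=\big\{E\in\R:\ \dist(E,\spec\uH_{\BG_\ux})\ge e^{-\sqrt L}\big\}.
\]

\noindent
\textbf{(1)} Suppose that $\BG_\ux$ is $M$-localised and $L$ is large. Decompose $\delta_\ux=\sum_\lambda\phi_\lambda$, where $\phi_\lambda=P_\lambda\delta_\ux$ and $P_\lambda$ are the eigenprojections of $\uH_{\BG_\ux}$. Extend $\phi_\lambda$ by zero. The vector $\chi_\lambda=(\uH-\lambda)\phi_\lambda$ arises only from hops out of $\BG_\ux$. Since $|\phi_\lambda(\uz)|\le p_\lambda(\ux)p_\lambda(\uz)$, \eqref{exit} and \eqref{size} give
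\[
e^{\sqrt L}\sum_\lambda\|\chi_\lambda\|_{\ell_1}\le2Nd\,L^{2C_0}e^{\sqrt L-ML/2}\le e^{-ML/3}.
\]
By the spectral theorem, $\|\one_{I_\ux}(\uH)\phi_\lambda\|_{\ell_2}\le e^{\sqrt L}\|\chi_\lambda\|_{\ell_2}$. Also, if $\Psi$ is an eigenfunction of $\uH$ with eigenvalue $E$, then $\langle\chi_\lambda,\Psi\rangle=(E-\lambda)\langle\phi_\lambda,\Psi\rangle$. Summing over $\lambda$, we obtain
\begin{equation}\label{two}
\|\one_{I_\ux}(\uH)\delta_\ux\|_{\ell_2}\le e^{-ML/3},\qquad
|\Psi(\ux)|\le e^{-ML/3}\|\Psi\|_\infty\quad\text{if }E\in I_\ux .
\end{equation}

\noindent
\textbf{(2)} Call a pair $(\ux,\uy)$ \emph{$L$-good} if $\BG_\ux$ and $\BG_\uy$ are $M$-localised and $I_\ux\cup I_\uy=\R$. Let $\rho(\ux,\uy)>12N^2L$. Apply Lemma \ref{Weg} with $r=3NL$ and $\epsilon=2e^{-\sqrt L}$. Since $\gamma(L)\le L^{1/4}$, for large $L$ we get
\begin{equation}\label{good}
\pr{(\ux,\uy)\text{ is not $L$-good}}\le3e^{-\gamma(L)}.
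\end{equation}

\noindent
\textbf{(3)} Let $\rho=\rho(\ux,\uy)$ be large, and take $L=\rho/(13N^2)$. If the pair is $L$-good and $|f|\le1$, we split $f=f\one_{I_\ux}+f\one_{\R\setminus I_\ux}$. As $\R\setminus I_\ux\subset I_\uy$, \eqref{two} yields $|\langle\delta_\ux,f(\uH)\delta_\uy\rangle|\le2e^{-ML/3}$. In any case this matrix element is at most $1$. The expectation in \eqref{B} is therefore at most $5e^{-\gamma(L)}$. Since $\ln L\ge\frac12\ln(1+\rho)$, this proves \eqref{B} with $c_*=c_1/2$. Bounded values of $\rho$ are absorbed in $C_*$.

\smallskip\noindent
\textbf{(4)} The right-hand side of \eqref{B} is summable in $\uy$. Hence, almost surely, for every $\ux$,
\[
\lim_{r\to\infty}\ \sup_{\tau\in\R}\ \sum_{\|\uy\|>r}\big|\langle\delta_\uy,e^{-i\tau\uH}\delta_\ux\rangle\big|^2=0 .
\]
By the RAGE theorem (see \cite[Chapter 2]{AW15}), a vector with this property lies in the pure point subspace of $\uH$. The vectors $\delta_\ux$ form a basis, so the spectrum is pure point.

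\smallskip\noindent
\textbf{(5)} Fix $\epsilon\in(0,1)$; it suffices to consider rational values. By \eqref{good} and the Borel--Cantelli lemma, there is almost surely $L(\omega)<\infty$ with the following property. For all integers $L\ge L(\omega)$, every pair with $\|\ux\|,\|\uy\|\le L^{3/\epsilon}$ and $\rho(\ux,\uy)>12N^2L$ is $L$-good. We may take $L(\omega)$ as large as we wish.

Let $\Psi$ be a normalised eigenfunction with eigenvalue $E$, and let $\uu$ be a point where $|\Psi|$ is maximal. Given $\ux$, put $L=\lfloor\rho(\ux,\uu)/(13N^2)\rfloor$. Suppose first that $L\ge L(\omega)+\|\uu\|^{\epsilon/2}$. Then
\[
\|\uu\|\le L^{2/\epsilon},\qquad\|\ux\|\le L^{2/\epsilon}+13N^2(L+1)\le L^{3/\epsilon},
\]
so $(\ux,\uu)$ is $L$-good. By \eqref{two} and the maximality of $|\Psi(\uu)|$, we have $E\notin I_\uu$. Thus $E\in I_\ux$, and $|\Psi(\ux)|\le e^{-ML/3}$. For smaller $L$ we use $|\Psi(\ux)|\le1$. In both cases
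\[
|\Psi(\ux)|\le\exp\Big(-\frac M3\big[L-L(\omega)-\|\uu\|^{\epsilon/2}\big]\Big).
\]
With $m=M/(39N^2)$ we have $ML/3\ge m\rho(\ux,\uu)-M/3$, and $\frac M3\|\uu\|^{\epsilon/2}\le\|\uu\|^\epsilon+M^2$. This gives \eqref{A}. The last assertion of (A) follows from $\rho(\ux,\uu)\ge\|\ux\|-\|\uu\|$.
\end{proof}

\end{document}
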